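\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\Lip}{{\rm Lip}^x}

\begin{document}
\title[Parabolic PDEs without Ellipticity]{Regularity of Lipschitz Solutions to Parabolic PDEs without Ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

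\begin{abstract}
We consider variational solutions with bounded spatial gradient to the Cauchy--Dirichlet problem for
\[
\partial_tu-\Div_x\nabla_\xi f(\nabla u)=0
\]
with time-dependent Lipschitz data. In two space dimensions we prove that $\nabla u$ is continuous for \emph{every} strictly convex integrand $f$. No smoothness, growth or ellipticity condition is imposed. In all dimensions and for every convex $f$ we prove that $\partial_tu$ is bounded for positive times, with an explicit estimate. Solutions of this kind exist under the time-dependent bounded slope condition whenever $f$ is convex and superlinear. The planar result rests on a gradient bound with an absolute constant, which we obtain from a maximum principle for mountain pass levels.
\end{abstract}

\subjclass[2020]{35K65, 35K67, 35B65, 49N60}
\keywords{Parabolic equations, convex integrands, gradient continuity, time derivative, bounded slope condition}
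\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be bounded and open, and let $f\colon\R^n\to\R$ be convex. By Haar's theorem \cite{Ha}, the integral $\int_\Omega f(\nabla v)\dx$ has a Lipschitz minimizer whenever the boundary values satisfy the bounded slope condition, and convexity is all that is asked of $f$. B\"ogelein, Duzaar, Marcellini and Signoriello \cite{BDMS} carried this over to the Cauchy--Dirichlet problem
\begin{equation}\label{CD}
\left\{\begin{array}{cl}
\partial_tu-\Div_x\nabla_\xi f(\nabla u)=0&\mbox{in }\Omega_T=\Omega\times(0,T),\\[3pt]
u=g&\mbox{on }\partial_{\mathcal P}\Omega_T,
\end{array}\right.
\end{equation}
for data independent of time. B\"ogelein, Duzaar and Treu \cite{BDT} treated time-dependent data, for integrands that are uniformly convex and have a bounded Hessian outside a ball. Their solutions have a bounded spatial gradient and, if $f\in C^1$, are $\frac12$-H\"older continuous in time.

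This leaves the question of how regular such solutions really are when no ellipticity is available. Continuity of the gradient is known for special structures. Examples are the parabolic $p$-Laplacian \cite{DF}, the $(1,p)$-Laplacian \cite{Ts}, and, away from the degenerate set, widely degenerate equations \cite{BDGP,St}. Bounds on the time derivative are known in $L^2$ for abstract gradient flows \cite{Br}, and in $L^\infty$ for homogeneous equations \cite{BC} and for equations of $p$-Laplace type \cite{LLYZ}.

For general strictly convex integrands even the stationary problem is delicate. Mooney \cite{Mo} constructed a Lipschitz minimizer in $\R^4$ that is not $C^1$. De Silva and Savin \cite{DSS} asked whether Lipschitz minimizers in the plane are always $C^1$. They proved this if $D^2f$ never degenerates from below and from above at the same point, or if it degenerates from below at finitely many points only. Lacombe and Lamy \cite{LL} allowed finitely many points of two-sided degeneracy. They also showed that the statement fails if $\nabla f$ is replaced by a strictly monotone field that is not a gradient. Further partial results are in \cite{La,LaTi,Ll}.

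In this paper we settle the planar question for the evolutionary problem \eqref{CD}, and we bound the time derivative in all dimensions.

\subsection{Lipschitz solutions}
We always assume that
\begin{equation}\label{ass:g}
g\colon\overline\Omega\times[0,T]\to\R\ \mbox{ is Lipschitz continuous},
\end{equation}
and we denote by $\Lambda$ its Lipschitz constant with respect to time. Let $\Lip_g(\Omega_T)$ be the class of bounded measurable functions $v$ such that, for a.e.\ $t$, the slice $v(t)$ is Lipschitz on $\overline\Omega$, with a constant independent of $t$, and equals $g(t)$ on $\partial\Omega$. We use the notion of solution from \cite{BDT}, which goes back to Lichnewsky and Temam \cite{LiTe}.

\begin{definition}\label{def:sol}
A function $u\in\Lip_g(\Omega_T)$ is a \emph{variational solution} to \eqref{CD} if
\begin{align}\label{VI}
\iint_{\Omega_\tau}f(\nabla u)\dx\dt
&\le\iint_{\Omega_\tau}\big[\partial_tv\,(v-u)+f(\nabla v)\big]\dx\dt\nonumber\\
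&\quad+\tfrac12\|v(0)-g(0)\|_{L^2(\Omega)}^2-\tfrac12\|(v-u)(\tau)\|_{L^2(\Omega)}^2
\end{align}
for a.e.\ $\tau\in[0,T]$ and all $v\in\Lip_g(\Omega_T)$ with $\partial_tv\in L^2(\Omega_T)$.
\end{definition}

\subsection{The main results}
Our principal result is the following.

\begin{theo}[Continuity of the gradient]\label{thm:C1}
Let $n=2$ and let $f\colon\R^2\to\R$ be strictly convex. Then every variational solution to \eqref{CD} satisfies $\nabla u\in C^0(\Omega\times(0,T],\R^2)$.
\end{theo}

The integrand need not be differentiable. A Lipschitz minimizer is a variational solution with $g=u$, so the stationary case of Theorem \ref{thm:C1} answers the question of De Silva and Savin. Strict convexity cannot be dropped. Indeed, if $f$ is affine on a segment, then every Lipschitz function whose gradient stays in that segment is a minimizer.

The second result holds for all convex integrands and in all dimensions.

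\begin{theo}[Lipschitz continuity in time]\label{thm:time}
Let $f\colon\R^n\to\R$ be convex, let $u$ be a variational solution to \eqref{CD}, and let $L$ be a common spatial Lipschitz constant of $u$ and $g$. Then $u\in C^0(\overline{\Omega_T})$ and
\begin{equation}\label{time}
|\partial_tu(x,t)|\le\Lambda+\Big(\frac nt\,\osc_{|\xi|\le L}f(\xi)\Big)^{\frac12}
\qquad\mbox{for a.e.\ }(x,t)\in\Omega_T.
\end{equation}
Moreover, $\partial_tu=\Div\sigma$ for a bounded field $\sigma$ with $\sigma\in\partial f(\nabla u)$ a.e.
\end{theo}

Both theorems apply to the solutions constructed in \cite{BDT}. The approximation used in their proof also gives existence under weaker hypotheses. As in \cite{BDT}, we say that $g$ satisfies the condition $t$-${\rm BSC}_Q$ if for all $x_o\in\partial\Omega$ and $t\in[0,T]$ there are $p^\pm\in\R^n$ with $|p^\pm|\le Q$ and
\[
p^-\cdot(x-x_o)\le g(x,t)-g(x_o,t)\le p^+\cdot(x-x_o)\qquad\mbox{for all }x\in\partial\Omega.
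\]
We require no regularity of the slopes $p^\pm$ in time.

\begin{theo}[Existence]\label{thm:ex}
Let $\Omega$ be convex, let $f$ be convex and superlinear, and let $g$ satisfy the $t$-${\rm BSC}_Q$. Then \eqref{CD} has a unique variational solution.
\end{theo}

Finally, our estimates combine to a smoothing effect for data that are merely bounded. We state it on a flat torus. The hypothesis on $f$ restricts its growth from below only.

\begin{theo}[Smoothing]\label{thm:smooth}
Let $f\colon\R^2\to[0,\infty)$ be convex and superlinear with $f(0)=0$. Assume that there is $p>1$ with $\zeta\cdot\xi\ge pf(\xi)$ whenever $\zeta\in\partial f(\xi)$. Let $u$ be the $L^2$-gradient flow of $\int_{\T^2}f(\nabla v)\dx$ starting from $u_o\in L^\infty(\T^2)$. Then
\[
t\,|\partial_tu|\le\frac{56}{p-1}\osc u_o,\qquad
t\,f(\nabla u)\le\frac{392}{(p-1)^2}\,(\osc u_o)^2\qquad\mbox{a.e.}
\]
If $f$ is strictly convex, then $\nabla u$ is continuous for $t>0$.
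\end{theo}

\subsection{Novelty and key technical tools}
Suppose for the moment that everything is smooth, and write $\sigma=\nabla f(\nabla u)$. The matrix $D\sigma$ has real eigenvalues, so that $\tr(D\sigma)^2\ge\frac1n|\partial_tu|^2$. It follows that
\[
t\,|\partial_tu|^2+n\,f(\nabla u)
\]
is a subsolution of the linearized equation, whatever the convex function $f$ is. The underlying identity is the flat case of Ohta's Bochner formula for convex Hamiltonians \cite{Oh}. A Bernstein argument for $\partial_tu$, and the resulting reduction to an elliptic equation on time slices, were used for the $p$-Laplacian by Lee, Lian, Yun and Zhang \cite{LLYZ}. In our setting spatial cut-off functions are not available, see \S\,\ref{sec:example}. We encode the boundary condition by two obstacles instead.

It remains to study $\Div\nabla f(\nabla u)\in L^\infty$ in the plane. Since the modulus of convexity of $f$ is arbitrary, the errors of a perturbation argument need not be summable. We proceed in three steps.

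First, for periodic functions we prove
\begin{equation}\label{LK}
f^*\big(\nabla f(\nabla v)\big)+f(0)\le7\,\|\Div\nabla f(\nabla v)\|_{L^\infty}\,\osc v.
\end{equation}
For this we add to $v$ one of Cellina's functions $sf^*((y-x)/s)$, which serve as barriers in \cite{Ce,BDT}, and study the mountain pass levels of the sum. In the plane these levels are strict subsolutions with respect to $y$.

Second, we show that all blow-ups are linear. A count of critical points shows that they are one-homogeneous, and the energy--momentum tensor excludes nonlinear cones.

Third, we localize \eqref{LK} by a degree argument. It produces a comparison function to which the periodic estimate applies and whose gradient dominates that of $u$ at a given point. The counting of nodal domains used there is classical in the theory of minimal surfaces, cf.\ \cite{FO}.

\subsection{An example}\label{sec:example}
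The bound \eqref{time} has no purely interior counterpart. Let $f(\xi)=|\xi_1|+\frac12|\xi|^2$ and, on $(-1,1)^2\times(-1,1)$, let
\[
u(x,t)=\eps\big(t+\tfrac12x_2^2\big)\log\big(t^2+x_2^4\big).
\]
The function $h=\partial_tu-\partial_{22}u$ is parabolically homogeneous of degree zero, so $|h|\le1$ for small $\eps$. The field $\sigma=(x_1h,\partial_2u)$ satisfies $\sigma\in\partial f(\nabla u)$ and $\Div\sigma=\partial_tu$. The gradient $\nabla u$ is bounded, but $\partial_tu$ is not. Hence Lipschitz continuity of the lateral data in time cannot be omitted in Theorem \ref{thm:time}. We do not know whether it can be omitted in Theorem \ref{thm:C1}.

\section{Notations and Preliminaries}

\subsection{Regular integrands}
We call $F\in C^\infty(\R^n)$ \emph{regular} if $\mu I\le D^2F\le\mu^{-1}I$ for some $\mu>0$. In this case the conjugate $F^*$ is regular and $\nabla F^*=(\nabla F)^{-1}$. The notation $F_j\to f$ always refers to regular integrands converging locally uniformly. Every convex $f$ is such a limit: mollify its Moreau envelopes and add $\frac1j|\xi|^2$.

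We use the following standard facts, see \cite[\S\S\,24--26]{Ro}. If $F_j\to f$, then the gradients $\nabla F_j$ are locally uniformly bounded, and for $\xi_j\to\xi$ all limit points of $\nabla F_j(\xi_j)$ lie in $\partial f(\xi)$. If $f$ is strictly convex and superlinear, then $f^*$ is finite, superlinear and of class $C^1$, and
\begin{equation}\label{conj}
F_j^*\to f^*\quad\mbox{in }C^1_{\rm loc}(\R^n).
\end{equation}
For strictly convex $f$, bounded sequences $\xi_k,\xi_k'$ and $\sigma_k\in\partial f(\xi_k)$, compactness gives
\begin{equation}\label{strict}
f(\xi_k')-f(\xi_k)-\sigma_k\cdot(\xi_k'-\xi_k)\to0\quad\Longrightarrow\quad|\xi_k'-\xi_k|\to0.
\end{equation}

For regular $F$ and smooth $v$ we write
\[
\sigma=\nabla F(\nabla v),\quad A=D^2F(\nabla v),\quad
\Delta_Fv=\Div\sigma,\quad\Gamma_Fv=\tr\big[(D\sigma)^2\big].
\]
The matrix $D\sigma=A\,D^2v$ is similar to $A^{1/2}D^2v\,A^{1/2}$. Its eigenvalues are therefore real and have the same signs as those of $D^2v$. In particular,
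\begin{equation}\label{CS}
\Gamma_Fv\ge\tfrac1n(\Delta_Fv)^2.
\end{equation}
For $e=F(\nabla v)$ we have $A\nabla e=(D\sigma)\sigma$. Taking the divergence, we obtain
\begin{align}
\Div(A\nabla e)&=\Gamma_Fv+\sigma\cdot\nabla\Delta_Fv,\label{Bochner}\\
\Gamma_Fv&=\Div\Div(\sigma\otimes\sigma)-2\Div(\sigma\,\Delta_Fv)+(\Delta_Fv)^2.\label{divdiv}
\end{align}
Replacing $(F(\xi),v)$ by $(F(-\xi),-v)$ reverses the sign of $\Delta_Fv$ and preserves $\Gamma_Fv$. This is what we mean by \emph{symmetry} below.

\subsection{Comparison functions}\label{sec:comp}
For $s>0$ and $y\in\R^n$ put
\begin{equation}\label{Phi}
\Phi(x)=v(x)+sF^*\Big(\frac{y-x}s\Big).
\end{equation}
Then $x$ is a critical point of $\Phi$ if and only if $y=x+s\sigma(x)$. At such a point
\begin{equation}\label{Hess}
A\,D^2\Phi(x)=D\sigma(x)+\tfrac1sI,
\end{equation}
so the eigenvalues of $D^2\Phi$ and of $D\sigma+\frac1sI$ have the same signs.

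We also need one-dimensional barriers. Given $p\in\R^n$ and a unit vector $\nu$, the function $\phi(r)=\nu\cdot\nabla F(p+r\nu)$ is an increasing diffeomorphism of $\R$. For $c,\kappa\in\R$ define $\theta$ by
\begin{equation}\label{1d}
\theta(0)=0,\qquad\phi(\theta'(r))=c+\kappa r.
\end{equation}
Then $\Delta_F\big[p\cdot x+\theta(\nu\cdot(x-x_o))\big]=\kappa$ for every $x_o$.

\subsection{Passage to the limit}
Let $F_j\to f$ and let $O$ be bounded and open. A sequence $v_j\in C^\infty(O)$ is called \emph{admissible} if it converges uniformly and if $\nabla v_j$ and $\Delta_{F_j}v_j$ are uniformly bounded.

\begin{lem}\label{lem:limit}
Let $v_j\to v$ be admissible and let $\sigma_j=\nabla F_j(\nabla v_j)\rightharpoonup\sigma$ weakly$^*$ in $L^\infty$. Then $\sigma\in\partial f(\nabla v)$ a.e. If $f$ is strictly convex, then $\nabla v_j\to\nabla v$ in measure. The same holds if the functions also depend on a time variable.
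\end{lem}

\begin{proof}
For $0\le\zeta\in C_c^\infty$ we have
\[
\int\zeta\,\sigma_j\cdot\nabla(v_j-v)=-\int(v_j-v)\Div(\zeta\sigma_j)\to0.
\]
By the convexity of $F_j$, every bounded measurable field $\eta$ therefore satisfies
\[
\int\zeta f(\eta)\ge\limsup_{j\to\infty}\int\zeta f(\nabla v_j)+\int\zeta\,\sigma\cdot(\eta-\nabla v).
\]
The first claim follows by weak lower semicontinuity. The choice $\eta=\nabla v$ then gives $\int\zeta\,[f(\nabla v_j)-f(\nabla v)-\sigma\cdot\nabla(v_j-v)]\to0$, and \eqref{strict} yields the second claim.
\end{proof}

\section{A bound for the time derivative}\label{sec:time}

\subsection{The penalized problem}
Fix a number $\bar L$ strictly larger than the spatial Lipschitz constant of $g$. For $x\in\R^n$ let
\[
\psi^+(x,t)=\min\Big\{c_o,\ \min_{y\in\partial\Omega}\big[g(y,t)+\bar L|x-y|\big]\Big\},
\]
where $c_o$ is so large that the truncation is inactive in $\overline\Omega$. For $x\in\Omega$ let
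\[
\psi^-(x,t)=\max_{y\in\partial\Omega}\big[g(y,t)-\bar L|x-y|\big].
\]
Outside $\Omega$ we set $\psi^-=g=\psi^+$. Then $\psi^-\le g\le\psi^+$. The three functions are $\bar L$-Lipschitz in $x$ and $\Lambda$-Lipschitz in $t$, and they equal $c_o$ for large $|x|$. We regard them as functions on a large flat torus $\T$.

By mollifying and adding small constants we find smooth uniform approximations $\psi_j^\pm$ of $\psi^\pm$ and $u_{o,j}$ of $g(0)$ with the same Lipschitz bounds, such that
\[
\psi_j^-\le\psi^-,\qquad\psi^+\le\psi_j^+,\qquad\psi_j^-(0)\le u_{o,j}\le\psi_j^+(0).
\]
Let $F_j\to f$. For $N_j>0$ let $u_j$ be the smooth solution on $\T\times[0,T]$ of
\begin{equation}\label{pen}
\partial_tu_j-\Delta_{F_j}u_j=\beta_j^--\beta_j^+,\qquad u_j(0)=u_{o,j},
\end{equation}
where
\[
\beta_j^+=\exp\big(N_j(u_j-\psi_j^+)\big),\qquad\beta_j^-=\exp\big(N_j(\psi_j^--u_j)\big).
\]
The equation is uniformly parabolic and its right-hand side decreases in $u_j$, so this solution exists by the classical theory \cite[Chapter V]{LSU}.

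\begin{prop}\label{prop:pen}
If $N_j\ge j$ is large enough, then $|\nabla u_j|\le\bar L$, $\psi_j^--\frac1j\le u_j\le\psi_j^++\frac1j$, and
\begin{equation}\label{timej}
|\partial_tu_j|\le\Lambda+\tfrac1j+\Big[\frac1t\Big(n\osc_{|\xi|\le\bar L}F_j+\tfrac1j\Big)\Big]^{\frac12}.
\end{equation}
\end{prop}

\begin{proof}
We drop the index $j$ and put $\delta=1/j$. The constants $C$ may depend on $j$, but not on $N$.

At a positive maximum of $u-\psi^+$ we have $\beta^-\le1$, and \eqref{pen} gives $\beta^+\le1+\Delta_F\psi^+-\partial_t\psi^+\le C$. Hence $u\le\psi^++N^{-1}\log C$, which is at most $\psi^++\delta$ for large $N$. The lower bound follows by symmetry.

Let $w=\partial_tu$, $\beta=\beta^++\beta^-$ and
\[
\Lc z=\partial_tz-\Div(A\nabla z)+N\beta z.
\]
For any derivative $\partial$ in space or time, \eqref{pen} gives
\begin{equation}\label{lin}
\Lc(\partial u)=N\beta^+\partial\psi^++N\beta^-\partial\psi^-.
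\end{equation}
The maximum principle yields $|\nabla u|\le\bar L$. Since $\beta^\pm\le1$ at $t=0$, it also yields $|w|\le C$.

Put $e=F(\nabla u)$ and $E=\max_{|\xi|\le\bar L}F$. By convexity, $\sigma\cdot\nabla(u-\psi^\pm)\ge e-E$. From $\partial_te=\sigma\cdot\nabla w$, \eqref{Bochner} and \eqref{CS} we obtain
\begin{equation}\label{Le}
\Lc(e-E)=-\Gamma_Fu-N\sum_\pm\beta^\pm\big[\sigma\cdot\nabla(u-\psi^\pm)-(e-E)\big]\le-\tfrac1n(\Delta_Fu)^2.
\end{equation}
Let $z=(|w|-\Lambda-\delta)_+$. On $\{z>0\}$ we have $\Lc z\le0$ by \eqref{lin}, and hence $\Lc(z^2)\le-N\beta z^2$. We claim that
\[
W:=tz^2+n(e-E)\le\delta,
\]
which implies \eqref{timej}. Suppose not. At a maximum point of $W$ we then have $tz^2>\delta$, and so $t>\delta/C^2$. At this point
\[
0<\Lc W\le(1-tN\beta)z^2-(\Delta_Fu)^2.
\]
This forces $tN\beta<1$. Hence $\beta<C^2/(\delta N)\le\delta$ for large $N$. But then $|\Delta_Fu|\ge|w|-\beta\ge z$, and the right-hand side above is not positive. This contradiction proves the claim.
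\end{proof}

Since $t^{-1/2}$ is integrable, the $u_j$ are equicontinuous. After passing to a subsequence, they converge uniformly to a function $\bar u$. It satisfies $\psi^-\le\bar u\le\psi^+$, $\bar u(0)=g(0)$, and \eqref{time} with $\bar L$ in place of $L$. In particular $\bar u\in\Lip_g(\Omega_T)$.

\subsection{Identification of the limit}

\begin{lem}\label{lem:ident}
Let $L<\bar L$.
\begin{enumerate}[label=\textnormal{(\arabic*)},leftmargin=*]
\item Every variational solution $u$ with spatial Lipschitz constant at most $L$ coincides with $\bar u$.
\item Suppose that $|\bar u(x,t)-g(y,t)|\le L|x-y|$ for all $x\in\Omega$, $y\in\partial\Omega$ and $t\in[0,T]$. Then $\beta_j^\pm\to0$ locally uniformly in $\Omega\times[0,T]$, we have $\partial_t\bar u=\Div\sigma$ with a bounded field $\sigma\in\partial f(\nabla\bar u)$, and $\bar u$ is a variational solution.
\end{enumerate}
\end{lem}

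\begin{proof}
(1) Insert $v_\eps=g+\min\{t/\eps,1\}(\bar u-g)$ in \eqref{VI}. As $\eps\downarrow0$ we have $\partial_tv_\eps\to\partial_t\bar u$ in $L^1(\Omega_T)$. Hence, for a.e.\ $\tau$,
\begin{equation}\label{id1}
\tfrac12\|(\bar u-u)(\tau)\|_{L^2(\Omega)}^2\le\iint_{\Omega_\tau}\big[\partial_t\bar u\,(\bar u-u)+f(\nabla\bar u)-f(\nabla u)\big]\dx\dt.
\end{equation}
Extend $u$ by $\psi^+$, so that $\psi_j^-\le u\le\psi_j^+$ on $\T$. Since $r\exp(-N_jr)\le1/N_j$ for all real $r$, we have
\[
(\beta_j^--\beta_j^+)(u_j-u)\le\beta_j^-(u_j-\psi_j^-)+\beta_j^+(\psi_j^+-u_j)\le2/N_j.
\]
Testing \eqref{pen} with $u_j-u$ and using convexity, we find
\[
\iint_{\T\times(0,\tau)}\big[\partial_tu_j\,(u_j-u)+F_j(\nabla u_j)-F_j(\nabla u)\big]\dx\dt\le2T|\T|/N_j.
\]
We let $j\to\infty$, using \eqref{timej} and lower semicontinuity. As $\bar u=u$ outside $\Omega$, it follows that the right-hand side of \eqref{id1} is not positive.

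(2) The hypothesis implies $\psi^-<\bar u<\psi^+$ in $\Omega\times[0,T]$, which gives the first claim. The second follows from Lemma \ref{lem:limit} on compact subsets of $\Omega_T$. Testing $\partial_t\bar u=\Div\sigma$ with $v-\bar u$ gives
\[
\iint_{\Omega_\tau}f(\nabla\bar u)\dx\dt\le\iint_{\Omega_\tau}\big[\partial_t\bar u\,(v-\bar u)+f(\nabla v)\big]\dx\dt.
\]
An integration by parts in time turns this into \eqref{VI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Let $\bar L>L$. By part (1) of Lemma \ref{lem:ident} we have $u=\bar u$, so part (2) applies. Letting $\bar L\downarrow L$ gives \eqref{time}.
\end{proof}

\section{Existence under the bounded slope condition}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $G$ be the spatial Lipschitz constant of $g$. Put $a=Q+G$ and $d_\Omega=\diam\Omega$, and let $S$ be the Lipschitz constant of $f$ on $B_{Q+a+1}$. By superlinearity there is $M>a$ such that
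\[
f(p+M\nu)-f(p)\ge M\big[S+2+(\Lambda+1)d_\Omega\big]\qquad\mbox{for }|p|\le Q,\ |\nu|=1.
\]
We carry out the construction of \S\,\ref{sec:time} with $\bar L=Q+M+1$.

Fix $x_o\in\partial\Omega$ and $t_o\in(0,T]$, and let $p=p^+$ be the corresponding upper slope. Choose a unit vector $\nu$ such that $d(x):=\nu\cdot(x-x_o)\ge0$ in $\Omega$. Define $\theta_j$ by \eqref{1d} for $F_j$, in the form
\[
\phi_j(\theta_j'(r))=\phi_j(a)+(\Lambda+1)(d_\Omega-r).
\]
For large $j$ we have $\phi_j(a)\le S+1$ and $\phi_j(M)\ge S+1+(\Lambda+1)d_\Omega$. Thus $a\le\theta_j'\le M$ on $[0,d_\Omega]$. The function
\[
b_j(x,t)=g(x_o,t_o)+p\cdot(x-x_o)+\theta_j(d(x))+\Lambda(t_o-t)
\]
solves $\partial_tb_j-\Delta_{F_j}b_j=1$. For $x\in\Omega$ there is $r\in[0,d(x)]$ with $x-r\nu\in\partial\Omega$. Therefore
\[
g(x,t_o)\le g(x_o,t_o)+p\cdot(x-x_o)+ar,
\]
and so $g\le b_j$ on $\overline\Omega\times[0,t_o]$.

At a positive maximum of $u_j-b_j$ in $\Omega\times(0,t_o]$, equation \eqref{pen} would give $\beta_j^-\ge1$. This is impossible, because $u_j>g\ge\psi_j^-$ there. On the parabolic boundary $u_j\to g$ uniformly. Letting $j\to\infty$, we obtain
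\[
\bar u(x,t_o)\le g(x_o,t_o)+(Q+M)|x-x_o|.
\]
The corresponding lower bound follows by symmetry. By Lemma \ref{lem:ident}\,(2), $\bar u$ is a variational solution. Uniqueness follows from Lemma \ref{lem:ident}\,(1), applied with a sufficiently large $\bar L$.
\end{proof}

\section{A universal gradient bound in the plane}

From now on $n=2$. For a regular integrand let
\[
\E_F(\xi)=\xi\cdot\nabla F(\xi)-F(\xi)+F(0)=F^*(\nabla F(\xi))+F(0).
\]
This quantity is non-negative and does not change if an affine function is added to $F$. The case $k=0$ of the next proposition gives \eqref{LK}.

\begin{prop}\label{prop:G}
Let $F$ be regular, let $v\in C^2(\R^2)$ be periodic with respect to a lattice, and let $k\ge0$ and $K>0$. If $|\Delta_Fv|\le K$ on the set $\{\E_F(\nabla v)>k\}$, then
\[
\E_F(\nabla v)\le2k+7K\osc v\qquad\mbox{in }\R^2.
\]
\end{prop}

\subsection{Passes and separating curves}
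We first isolate the topological part of the argument. Let $\Phi\colon\R^2\to\R$ be real analytic with $\Phi(x)\to\infty$ as $|x|\to\infty$, and let $m\in\R$. Assume that
\begin{equation}\label{nomax}
D^2\Phi\mbox{ has a positive eigenvalue at every critical point in }\{\Phi\ge m\}.
\end{equation}
We call a critical point $z$ with $\Phi(z)=m$ a \emph{pass} if $\{\Phi<m\}$ has two local components at $z$.

\begin{lem}\label{lem:pass}
Under these assumptions the following holds.
\begin{enumerate}[label=\textnormal{(\arabic*)},leftmargin=*]
\item Let $z$ be a pass and let $\nu$ be a unit vector with $D^2\Phi(z)(\nu,\nu)>0$. Then there is a closed curve $\gamma$ that coincides with the line $z+\R\nu$ near $z$, satisfies $\Phi>m$ on $\gamma\setminus\{z\}$, and separates the two local components.
\item Let $x,y$ lie in different components of $\{\Phi<m\}$, but in the same component of $\{\Phi\le m\}$. Then there is a pass such that every curve as in \textnormal{(1)} separates $x$ from $y$.
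\end{enumerate}
\end{lem}

\begin{proof}
A bounded component of $\{\Phi>m\}$ would contain a local maximum, contrary to \eqref{nomax}. Since its complement is compact, $\{\Phi>m\}$ is therefore connected.

Let $z$ be a critical point at level $m$ and let $D^2\Phi(z)(\nu,\nu)>0$. We use coordinates $z+r\nu+t\nu^\perp$. In a suitable small rectangle $\mathcal R=\{|r|\le\varrho,\,|t|\le\varrho'\}$ we have $\partial_r^2\Phi>0$, and $\Phi>m$ for $|r|=\varrho$. Moreover, $\varphi(t)=\min_r\Phi$ is analytic and is attained along an analytic arc.

Suppose that $\varphi\equiv m$. Then this arc consists of critical points, and $\Phi>m$ on both sides of it. By analyticity the set of all points $z$ of this kind is closed, so it is a compact one-dimensional manifold. It therefore contains a Jordan curve with points of $\{\Phi>m\}$ on both sides, which is impossible.

Hence, after shrinking $\varrho'$, the function $\varphi-m$ has a strict sign for $t>0$ and a strict sign for $t<0$. It follows that $\{\Phi<m\}\cap\mathcal R$ has at most one component on each side of the line $\{t=0\}$, and that $\{\Phi\le m\}\cap\mathcal R$ consists of $z$ and the closures of these components. The point $z$ is a pass exactly when both components are present. At a regular point of the level set there is a single local component.

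To prove (1), join the end points of the segment $\mathcal R\cap\{t=0\}$ by a path in $\{\Phi>m\}$. The winding numbers of the resulting closed curve about the two local components differ by one.

To prove (2), note that the local description has the following consequences. The compact set $\{\Phi\le m\}$ consists of finitely many isolated points and the closures of the finitely many components of $\{\Phi<m\}$. Two of these closures can meet only at passes, and each pass lies in at most two of them. Thus there is a chain of distinct components $O_1\ni x,\,O_2,\dots,O_l\ni y$ and distinct passes $z_i\in\overline{O_i}\cap\overline{O_{i+1}}$. Take $z=z_1$. The sets $O_1$ and $O_2\cup\{z_2\}\cup\dots\cup O_l$ are connected and miss $\gamma$, and each contains one of the two local components at $z$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:G}}
We may assume that $F$ and $v$ are real analytic. Indeed, we can convolve $F$ with a Gaussian and approximate $v$ in $C^2$ by trigonometric polynomials, at the cost of increasing $k$ and $K$ arbitrarily little. We may also assume $F(0)=0$, $\nabla F(0)=0$ and $0\le v\le\omega:=\osc v$. Then $F^*\ge0=F^*(0)$ and $\E_F(\nabla v)=F^*(\sigma)$.

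Suppose that at some point $x_o$ the vector $\sigma_o=\sigma(x_o)$ satisfies
\[
F^*(\sigma_o)>2k+7K\omega.
\]
Let $\lambda_o$ be the smaller eigenvalue of $D\sigma(x_o)$. Choose $s\in\{\frac1{3K},\frac1{7K}\}$ such that
\begin{equation}\label{window}
\lambda_o\notin\big[-\tfrac1s,-\tfrac1{2s}\big].
\end{equation}
This is possible because the two intervals are disjoint. Note that $\frac1{2s}>K$.

\smallskip
\textit{Step 1: An auxiliary function.} Define
\begin{align*}
\Phi_y(x)&=v(x)+2sF^*\Big(\frac{y-x}{2s}\Big),\\
\Theta_y(x)&=v(x)+sF^*\Big(\frac{y-x}s-\sigma_o\Big)+sF^*(\sigma_o).
\end{align*}
By the uniform convexity of $F^*$, there is $c>0$ with
\begin{equation}\label{order}
\Theta_y(x)\ge\Phi_y(x)+c\,|y-x-2s\sigma_o|^2.
\end{equation}
Moreover, since $7sK\ge1$,
\[
\Theta_y(x)>m_o:=2sk+\omega\ge\Phi_y(y)\qquad\mbox{for all }x,y.
\]
At a critical point of $\Phi_y$ with value above $m_o$ we have $F^*(\sigma)>k$, and hence $|\Delta_Fv|\le K$. There the trace of $D\sigma+\frac1{2s}I$ is positive. By \eqref{Hess}, Lemma \ref{lem:pass} applies to $\Phi_y$ at every level $m>m_o$.

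Consider the mountain pass level
\[
P_y(x)=\inf\Big\{\max_\alpha\Phi_y:\ \alpha\mbox{ is a path from $x$ to $y$}\Big\},
\]
and let $\Psi(x,y)=P_y(x)-\Theta_y(x)$. The function $\Psi$ is continuous, and it is invariant under simultaneous lattice translations of $x$ and $y$. Using the straight path we see that $P_y(x)\le\Phi_y(x)+\omega$. In view of \eqref{order}, $\Psi$ attains its maximum.

\smallskip
\textit{Step 2: The maximum is positive.} Let $y_o=x_o+2s\sigma_o\ne x_o$. Then $x_o$ is a critical point of both $\Phi_{y_o}$ and $\Theta_{y_o}$, with the same value $m>m_o$. The two Hessians at $x_o$ are $A^{-1}(D\sigma+\frac1{2s}I)$ and $A^{-1}(D\sigma+\frac1sI)$. By \eqref{window} there are two cases.

If $\lambda_o>-\frac1{2s}$, then $x_o$ is a strict local minimum of $\Phi_{y_o}$. Hence $P_{y_o}(x_o)>m$, that is, $\Psi(x_o,y_o)>0$.

If $\lambda_o<-\frac1s$, then $x_o$ is a nondegenerate saddle of $\Phi_{y_o}$, and so a pass. Move slightly from $x_o$, in both senses, along a direction in which $D^2\Theta_{y_o}(x_o)$ is negative. This gives one point in each local component at which $\Phi_{y_o}\le\Theta_{y_o}<m$. The curve from Lemma \ref{lem:pass}\,(1) separates one of these points, say $x$, from $y_o$. Thus $P_{y_o}(x)\ge m>\Theta_{y_o}(x)$.

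\smallskip
\textit{Step 3: Contradiction at a maximum point.} Let $(\bar x,\bar y)$ maximize $\Psi$, and now let $m=P_{\bar y}(\bar x)$. By Step 2, $m$ is larger than $m_o$, $\Phi_{\bar y}(\bar x)$ and $\Phi_{\bar y}(\bar y)$. By the definition of $m$, the points $\bar x$ and $\bar y$ lie in different components of $\{\Phi_{\bar y}<m\}$. They lie in the same component of $\{\Phi_{\bar y}\le m\}$, because a decreasing intersection of continua is connected. Let $z$ be the pass from Lemma \ref{lem:pass}\,(2).

The Hessian of $\Phi_{\bar y}$ at $z$ is not positive definite, so one eigenvalue of $D\sigma(z)$ is at most $-\frac1{2s}$. The other is then at least $\frac1{2s}-K>0$. Hence there is a unit vector $\nu$ with
\[
h:=D^2v(z)(\nu,\nu)>0.
\]
Let $\gamma$ be the curve from Lemma \ref{lem:pass}\,(1) for this $\nu$, and put $V(y)=\min_\gamma\Phi_y$. For $y$ near $\bar y$ this minimum is attained at a single point $z(y)=z+r(y)\nu$. The function $r$ is smooth and is determined by
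\[
\nu\cdot\nabla v(z+r\nu)=\nu\cdot\nabla F^*\Big(\frac{y-z-r\nu}{2s}\Big).
\]
Let $h^*=D^2F^*(\sigma(z))(\nu,\nu)>0$. Differentiating with respect to $y$ in the direction $\nu$, we find
\[
\partial_\nu r(\bar y)=\frac{h^*}{h^*+2sh}<1.
\]
Since $\nabla V(y)=\nabla F^*\big(\frac{y-z(y)}{2s}\big)$, this gives
\begin{equation}\label{sub}
\Delta_FV(\bar y)=\Div_y\frac{y-z(y)}{2s}\Big|_{y=\bar y}=\frac{2-\partial_\nu r(\bar y)}{2s}>\frac1{2s}>K.
\end{equation}

For small $\zeta\in\R^2$ the curve $\gamma$ separates $\bar x+\zeta$ from $\bar y+\zeta$. Therefore $P_{\bar y+\zeta}(\bar x+\zeta)\ge V(\bar y+\zeta)$, with equality for $\zeta=0$. Also, $\Theta_{\bar y+\zeta}(\bar x+\zeta)-v(\bar x+\zeta)$ does not depend on $\zeta$. It follows that
\[
\zeta\mapsto V(\bar y+\zeta)-v(\bar x+\zeta)
\]
has a local maximum at $0$. Hence $\nabla v(\bar x)=\nabla V(\bar y)=\nabla v(z)$ and $D^2V(\bar y)\le D^2v(\bar x)$. The first relation shows that $\E_F(\nabla v(\bar x))>k$. The second then gives $\Delta_FV(\bar y)\le\Delta_Fv(\bar x)\le K$, which contradicts \eqref{sub}.\qed

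\section{Blow-ups and flatness}

Throughout this section $f\colon\R^2\to\R$ is strictly convex and superlinear, and $F_j\to f$.

\subsection{Classification of blow-ups}

\begin{prop}\label{prop:blow}
Let $v$ be the limit of an admissible sequence in a neighborhood of $x_o$. Then every locally uniform limit $U$ of $r_k^{-1}[v(x_o+r_kx)-v(x_o)]$ with $r_k\downarrow0$ is linear.
\end{prop}

\begin{proof}
\textit{Step 1: Rescaling.} Let $x_o=0$ and let $v_j\to v$ be the admissible sequence. By \eqref{divdiv}, the non-negative functions $\Gamma_{F_j}v_j$ are bounded in $L^1_{\rm loc}$. (For the homogeneous equation this bound appears in \cite{DSS}.) A subsequence converges weakly$^*$ to a Radon measure $\mu$, and $\mu(\overline B_r\setminus\{0\})\to0$ as $r\downarrow0$.

In the plane, $\int\Gamma_Fv\dx$ is invariant under the scaling $v\mapsto r^{-1}v(r\,\cdot)$. Choose $j_k$ large enough, write $F_k$ for $F_{j_k}$, and set
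\[
U_k(x)=r_k^{-1}\big[v_{j_k}(r_kx)-v_{j_k}(0)\big]\qquad\mbox{for }|x|<R_k:=r_k^{-1/2}.
\]
Then $U_k\to U$ locally uniformly, $\Delta_{F_k}U_k\to0$ uniformly, and
\begin{equation}\label{nocurv}
\Gamma_{F_k}U_k\to0\quad\mbox{in }L^1_{\rm loc}(\R^2\setminus\{0\}).
\end{equation}
Moreover, $|\nabla U_k|\le L$ and $|\sigma_k|\le S$ for some $L$ and $S$, where $\sigma_k=\nabla F_k(\nabla U_k)$. By Lemma \ref{lem:limit} we may assume that $\nabla U_k\to\nabla U$ a.e.\ and that $\sigma_k\rightharpoonup\sigma\in\partial f(\nabla U)$ weakly$^*$.

\smallskip
\textit{Step 2: $U$ is one-homogeneous.} Fix $R,\delta>0$. By \eqref{conj} there is $s>0$ such that, for all large $k$,
\begin{equation}\label{Taylor}
s\big[F_k^*(\zeta+x/s)-F_k^*(\zeta)\big]\le\nabla F_k^*(\zeta)\cdot x+\delta\qquad\mbox{for }|\zeta|\le S,\ |x|\le R.
\end{equation}
Let $\Phi_y$ be given by \eqref{Phi} for $U_k$ and $F_k$, and let $X_k(x)=x+s\sigma_k(x)$. We estimate the measure of
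\[
E_k=\big\{x\in B_R:\ U_k(x)-x\cdot\nabla U_k(x)>2\delta\big\}.
\]
If $x\in E_k$ and $y=X_k(x)$, then $x$ is a critical point of $\Phi_y$, and $\Phi_y(x)>\Phi_y(0)+\delta$ by \eqref{Taylor}. Let us call critical points with this property \emph{high}. For $y\in B_{R+sS}$, all critical points of $\Phi_y$ lie in $B':=B_{R+2sS}$. The functions $\Phi_y$ are uniformly Lipschitz on $B'$. Hence the high critical points lie outside a ball $B_\varrho$, with $\varrho>0$ independent of $y$ and $k$.

Since $F_k^*(\zeta)\ge(L+1)|\zeta|-C$, we have $\Phi_y(x)\ge|x|-C'$. So for large $k$ some sublevel set of $\Phi_y$ contains $B'$ and is a compact subset of $B_{R_k}$. This set is connected, since each of its components contains a local minimum and thus meets $B'$.

By Sard's theorem and \eqref{Hess}, $\Phi_y$ is a Morse function for a.e.\ $y$. Raise the level from $\Phi_y(0)+\delta$, where the sublevel set is not empty, to the level just described. Each local minimum adds a component, each saddle removes at most one, and maxima do not change their number. Therefore
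\begin{equation}\label{Morse}
\#\{\mbox{high local minima of }\Phi_y\}\le\#\{\mbox{high saddles of }\Phi_y\}.
\end{equation}

Let $q=s^2\Gamma_{F_k}U_k$. Where $q\le\frac14$, both eigenvalues of $DX_k$ are at least $\frac12$. Such a point $x$ is a local minimum of $\Phi_{X_k(x)}$, and $\det DX_k\ge\frac14$ there. At a saddle we have $q\ge1$, and hence $|\det DX_k|\le4q$. We integrate \eqref{Morse} over $y\in B_{R+sS}$ and apply the area formula. This gives
\[
\tfrac14\big|E_k\cap\{q\le\tfrac14\}\big|\le4\int_{B'\setminus B_\varrho}q\dx.
\]
Together with Chebyshev's inequality we obtain $|E_k|\le20\int_{B'\setminus B_\varrho}q\dx$, which tends to $0$ by \eqref{nocurv}. Since $R$ and $\delta$ are arbitrary, $U\le x\cdot\nabla U$ a.e. The opposite inequality follows by symmetry. Thus $U$ is one-homogeneous.

\smallskip
\textit{Step 3: An identity for cones.} Write $\xi=\nabla U$. For the approximations we have
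\[
\Div\big[F_k(\nabla U_k)e_2-\partial_2U_k\,\sigma_k\big]=-\partial_2U_k\,\Delta_{F_k}U_k.
\]
In the limit we obtain
\begin{equation}\label{cons}
\sigma\in\partial f(\xi),\qquad\Div\sigma=0,\qquad\Div\big[f(\xi)e_2-\xi_2\sigma\big]=0.
\end{equation}
Since $\xi$ is zero-homogeneous, these conditions on $\sigma$ are invariant under dilations. They are also convex and weakly$^*$ closed. Replacing $\sigma$ by a weak$^*$ limit of $\frac1l\int_0^l\sigma(\mathrm e^\tau x)\,\mathrm d\tau$ as $l\to\infty$, we may assume that $\sigma$ is zero-homogeneous.

In the half-plane $\{x_1>0\}$ we regard $\xi$ and $\sigma$ as functions of $t=x_2/x_1$. Let $r,\tau$ be Lebesgue points of $(\xi,\sigma)$. By \eqref{cons}, and because $\xi$ is a gradient, the field
\[
Y=\big[f(\xi)-\sigma(r)\cdot\xi\big]e_2-\big(\xi_2-\xi_2(\tau)\big)\big(\sigma-\sigma(r)\big)
\]
is divergence free. For a zero-homogeneous field this means that $(Y_2-tY_1)'=-Y_1$. The second term of $Y$ vanishes at $t=r$ and at $t=\tau$. Hence
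\begin{align}\label{Breg}
\mathcal B(\tau,r)&:=f(\xi(\tau))-f(\xi(r))-\sigma(r)\cdot\big(\xi(\tau)-\xi(r)\big)\nonumber\\
&\phantom{:}=\int_r^\tau\big(\xi_2(t)-\xi_2(\tau)\big)\big(\sigma_1(t)-\sigma_1(r)\big)\dt.
\end{align}

\smallskip
\textit{Step 4: $U$ is linear.} Fix a bounded interval $J$ and $\eps>0$. Choose distinct Lebesgue points $\tau_0,\tau_1\in J$ at which $\xi_2$ is within $\eps$ of its essential infimum and its essential supremum over $J$, respectively. Then choose a Lebesgue point $r$ between them, as follows. If $\tau_0<\tau_1$, let $\sigma_1(r)$ be within $\eps$ of the essential infimum of $\sigma_1$ over $(\tau_0,\tau_1)$. If $\tau_1<\tau_0$, let it be within $\eps$ of the essential supremum of $\sigma_1$ over $(\tau_1,\tau_0)$.

In both cases the signs of the two factors in \eqref{Breg} give
\[
\mathcal B(\tau_0,r)\le C\eps\qquad\mbox{and}\qquad\mathcal B(\tau_1,r)\le C\eps,
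\]
with $C=C(L,S,|J|)$. By \eqref{strict}, $|\xi(\tau_0)-\xi(\tau_1)|\to0$ as $\eps\downarrow0$. So $\xi_2$ is constant on $J$. As $J$ is arbitrary and $U$ is homogeneous, $U$ is linear in $\{x_1>0\}$. After a rotation the same argument applies to every half-plane through the origin, and the claim follows.
\end{proof}

\subsection{Flatness implies a pointwise gradient estimate}

\begin{prop}\label{prop:flat}
Let $u_j\in C^\infty(B_{R_j})$ with $R_j\to\infty$. If $u_j\to p\cdot x$ and $h_j:=\Delta_{F_j}u_j\to0$ locally uniformly, then $\nabla u_j(0)\to p$.
\end{prop}

\begin{proof}
It suffices to argue along a subsequence. We replace $u_j$ by $u_j-p\cdot x$ and $F_j(\xi)$ by $F_j(p+\xi)-F_j(p)-\nabla F_j(p)\cdot\xi$. Thus we may assume that $p=0$ and that $F_j,f,F_j^*,f^*$ are non-negative and vanish at the origin.

Choose $R$ such that $f^*\ge3$ outside $B_{R-1}$, and put $B=B_R$. Let $\kappa_j=\sup_{B_{2R}}|h_j|$. Fix $\eta\in(0,1)$. Below, $j$ is large depending on $\eta$, and the constants $C$ are independent of $j$, $\eta$ and the parameter $b$.

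\smallskip
\textit{Step 1: A family of comparison functions.} Let $\psi_j=F_j^*-\eta$. Then $\Delta_{F_j}\psi_j=2$, and $\psi_j\ge1$ outside $B_{R-1}$. Let $\beta_j$ be a smooth non-decreasing function that equals $0$ on $(-\infty,-\frac1j]$ and $3$ on $[0,\infty)$. For $b\in\overline B$ let $v_b=v_{b,j}$ solve
\[
\Delta_{F_j}v_b=h_j(\,\cdot-b)+\beta_j(v_b-\psi_j)\quad\mbox{in }B,\qquad v_b=0\quad\mbox{on }\partial B.
\]
This is the Euler--Lagrange equation of a strictly convex, uniformly elliptic functional. Its solution is unique, is smooth up to the boundary, and depends continuously on $b$ in $C^1(\overline B)$, cf.\ \cite{GT}. Since $\kappa_j\le1$, the function $\psi_j$ is a supersolution. Hence
\begin{equation}\label{below}
v_b\le\psi_j,\qquad|\Delta_{F_j}v_b|\le4.
\end{equation}

For $x_1\in\partial B$ with inner normal $\nu$, let $d(x)=\nu\cdot(x-x_1)$. Consider the functions \eqref{1d} with $p=0$, $c=\phi_j(a)$ and $\kappa=\pm\kappa_j$. Since $f$ is strictly convex and $\kappa_j\to0$, we have $\theta'\to a$ as $j\to\infty$, uniformly on $[0,2R]$ and in $\nu$. For any $a>0$ and $\kappa=-\kappa_j$, the function $\theta(d)$ is an upper barrier. For $a=-2\eta$ and $\kappa=\kappa_j$ it is a lower barrier. Indeed, $\theta(d)-\psi_j\le-\eta/2$ both where $d\ge1$ and where $d\le1$, so the term $\beta_j$ vanishes. Consequently
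\begin{equation}\label{bdry}
-3\eta\,(R-|x|)\le v_b(x)\le\eps_j(R-|x|),\qquad\mbox{where }\eps_j\to0.
\end{equation}

In particular $|\nabla v_b|\le3\eta$ on $\partial B$. Extend $v_b$ smoothly across $\partial B$, cut it off in a thin collar, and continue it periodically. The extension has oscillation at most $C\eta$. Outside the copies of $B$ it satisfies $|\nabla v_b|\le C\eta$, and hence $\E_{F_j}(\nabla v_b)\le C\eta$. Proposition \ref{prop:G}, with $k=C\eta$ and $K=4$, now gives $\E_{F_j}(\nabla v_b)\le C\eta$ everywhere. Recall \eqref{conj}, and note that $\nabla f^*$ vanishes on the compact set $\{f^*=0\}$. We conclude that
\begin{equation}\label{small}
|\nabla v_b|\le\delta(\eta)\quad\mbox{in }B,\qquad\mbox{where }\delta(\eta)\to0\mbox{ as }\eta\downarrow0.
\end{equation}

\smallskip
\textit{Step 2: The penalization acts only at negative levels.} We claim that there is $\eta'\in(0,\eta/2)$ such that, for all large $j$ and all $b$,
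\begin{equation}\label{gap}
\beta_j(v_b-\psi_j)=0\quad\mbox{outside }D_j:=\{\psi_j\le-2\eta'\}.
\end{equation}
Otherwise, along a subsequence, there are $b_j$ and $x_j\to\bar x$ with
\[
v_{b_j}(x_j)>\psi_j(x_j)-\tfrac1j\qquad\mbox{and}\qquad\liminf_{j\to\infty}\psi_j(x_j)\ge0.
\]
By \eqref{below} and \eqref{small}, a further subsequence of $v_{b_j}$ is admissible. By \eqref{below} and \eqref{bdry}, its limit $v$ satisfies $v\le\min\{f^*-\eta,0\}$. Moreover, $v(\bar x)=f^*(\bar x)-\eta=0$. In particular $\bar x\in B$ and $\nabla f^*(\bar x)\ne0$. By Proposition \ref{prop:blow}, a blow-up of $v$ at $\bar x$ is a linear function lying below $\min\{\nabla f^*(\bar x)\cdot x,0\}$. There is no such function, and \eqref{gap} follows.

\smallskip
\textit{Step 3: A regular nodal line.} Fix $j$ so large that, in addition, $|u_j|<\eta'$ on $\overline B_{2R}$. Put
\[
w_b(x)=v_b(x)-u_j(x-b)+\eta'.
\]
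Then $w_b>0$ on $\partial B$, and $w_b<0$ on the non-empty compact convex set $D_j\subset B$. By \eqref{gap}, $w_b$ solves in $B\setminus D_j$ a linear equation $\Div(M\nabla w_b)=0$ with a smooth positive definite matrix $M$. By the maximum principle, every component of $\{w_b<0\}$ meets $D_j$ and every component of $\{w_b>0\}\subset\overline B$ meets $\partial B$. So both sets are connected.

Suppose that $w_b$ and $\nabla w_b$ vanish at the same point. By the theorem of Hartman and Wintner \cite{HW}, at least four sectors of alternating sign then meet at this point. By the Jordan curve theorem, this is incompatible with the connectedness of both sets. Therefore
\begin{equation}\label{regular}
\nabla w_b\ne0\quad\mbox{on }\{w_b=0\}.
\end{equation}
It follows that $\{w_b<0\}$ is a smooth Jordan domain, and $\nabla w_b$ points outward along its boundary.

\smallskip
\textit{Step 4: The degree argument.} On $[0,1]\times\overline B$ consider
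\[
\mathcal O=\big\{(\tau,b):\ w_{\tau b}(b)<0\big\},\qquad\mathcal N(\tau,b)=(\nabla w_{\tau b})(b).
\]
The set $\mathcal O$ is relatively open, and its closure does not meet $[0,1]\times\partial B$. By \eqref{regular}, the continuous map $\mathcal N$ has no zero on the relative boundary of $\mathcal O$. Denote the slices of $\mathcal O$ by $\mathcal O_\tau$. The homotopy invariance of the Brouwer degree gives
\[
\deg\big(\mathcal N(1,\cdot),\mathcal O_1,0\big)=\deg\big(\nabla w_0,\{w_0<0\},0\big)=1.
\]

Let $\xi_o=\nabla u_j(0)$ and assume $\xi_o\ne0$. If $\mathcal N(1,\cdot)$ were nowhere on $\partial\mathcal O_1$ a positive multiple of $\xi_o$, the linear homotopy to the constant map $-\xi_o$ would show that the degree is $0$. Hence there are $b\in B$ and $\lambda>0$ with
\[
\nabla v_b(b)-\xi_o=\lambda\xi_o.
\]
By \eqref{small}, $|\nabla u_j(0)|\le|\nabla v_b(b)|\le\delta(\eta)$. This holds for all large $j$, and $\eta$ is arbitrary.
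\end{proof}

\begin{prop}\label{prop:E}
If $v_j\to v$ is admissible in $O\subset\R^2$, then $v\in C^1(O)$ and $\nabla v_j\to\nabla v$ locally uniformly.
\end{prop}

\begin{proof}
Let $x_o\in O$. By Proposition \ref{prop:blow}, the rescalings of $v$ at $x_o$ converge along some $r_k\downarrow0$ to a linear function $p\cdot x$. We claim that for every $\eps>0$ there is $k$ such that $|\nabla v_j-p|\le\eps$ in $B_{r_k}(x_o)$ for all large $j$.

Otherwise we can choose $j_k\to\infty$ and $x_k\in B_{r_k}(x_o)$ with
\[
\|v_{j_k}-v\|_{L^\infty}\le r_k/k\qquad\mbox{and}\qquad|\nabla v_{j_k}(x_k)-p|>\eps.
\]
The functions $r_k^{-1}[v_{j_k}(x_k+r_kx)-v_{j_k}(x_k)]$ then contradict Proposition \ref{prop:flat}.

The claim shows that $\nabla v_j$ is a uniform Cauchy sequence on compact subsets of $O$.
\end{proof}

\section{Regularity of solutions and proofs of Theorems \ref{thm:C1} and \ref{thm:smooth}}

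\begin{proof}[Proof of Theorem \ref{thm:C1}]
Let $L$ be a common spatial Lipschitz constant of $u$ and $g$. Adding $(|\xi|-L)_+^2$ to $f$ preserves \eqref{VI}, so we may assume that $f$ is superlinear. Let $u_j$ be the approximations from \S\,\ref{sec:time} with $\bar L=L+1$. By Proposition \ref{prop:pen} and Lemma \ref{lem:ident}, $u_j\to u$ uniformly, $|\nabla u_j|\le\bar L$, and
\[
\Delta_{F_j}u_j=\partial_tu_j-\beta_j^-+\beta_j^+
\]
is uniformly bounded on compact subsets of $\Omega\times(0,T]$.

Consequently, whenever $t_j\to t\in(0,T]$, the sequence $u_j(\cdot,t_j)$ is admissible in every $O\Subset\Omega$, with limit $u(\cdot,t)$. By Proposition \ref{prop:E}, $u(\cdot,t)\in C^1(\Omega)$ and
\[
\nabla u_j(x_j,t_j)\to\nabla u(x,t)\qquad\mbox{whenever }(x_j,t_j)\to(x,t)\in\Omega\times(0,T].
\]
The same holds along every subsequence. This continuous convergence implies that $\nabla u$ is continuous in $\Omega\times(0,T]$.
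\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\omega=\osc u_o$ and fix $T>0$. Assume first that $u_o$ is Lipschitz. Let $u_j$ solve $\partial_tu_j=\Delta_{F_j}u_j$ on $\T^2\times[0,T]$, with mollifications of $u_o$ as initial data. By the maximum principle, $\osc u_j\le\omega$ and the gradients $\nabla u_j$ are uniformly bounded. Put
\[
K_j(t)=\max|\partial_tu_j(\cdot,t)|,\qquad E_j(t)=\max F_j(\nabla u_j(\cdot,t)).
\]
By \eqref{Bochner} and \eqref{CS}, the function $(t-t_o)|\partial_tu_j|^2+2F_j(\nabla u_j)$ is a subsolution of the linearized equation for $t>t_o$. Hence
\begin{equation}\label{KE}
tK_j(t)^2\le4E_j(t/2)+o(1),
\end{equation}
where $o(1)\to0$ as $j\to\infty$, uniformly in $t$. The hypothesis on $f$ gives $\E_{F_j}\ge(p-1)F_j-o(1)$ on bounded sets. Proposition \ref{prop:G} therefore yields
\begin{equation}\label{EK}
(p-1)E_j(t)\le7\omega K_j(t)+o(1).
\end{equation}
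For $S_j=\max_{[0,T]}tK_j(t)$, the two inequalities combine to
\[
S_j^2\le\frac{56\,\omega}{p-1}\,S_j+o(1).
\]
Thus $\limsup S_j\le56\,\omega/(p-1)$, and \eqref{EK} gives $\limsup tE_j(t)\le392\,\omega^2/(p-1)^2$.

By \eqref{KE}, a subsequence of $u_j$ converges uniformly. By Lemma \ref{lem:limit}, the limit solves $\partial_tu=\Div\sigma$ with a bounded field $\sigma\in\partial f(\nabla u)$, so it is the gradient flow. Both estimates pass to the limit.

For $u_o\in L^\infty$ we mollify the datum. The estimates depend on $\omega$ only, and they persist because the flow is an $L^2$-contraction \cite{Br}. In particular $u(t_o)$ is Lipschitz for every $t_o>0$. If $f$ is strictly convex, we restart the approximation at $t_o$ and apply Proposition \ref{prop:E} as in the preceding proof.
\end{proof}

\end{document}
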